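\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}\newcommand{\N}{\mathbb N}\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Ocal}{\mathcal O}\newcommand{\Scal}{\mathcal S}\newcommand{\Mcal}{\mathcal M}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Av}{\mathrm{Av}}\newcommand{\height}{\mathrm{ht}}
\DeclareMathOperator{\nr}{nr}\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title[Simultaneous equidistribution of Hecke orbits]{Primitive rational points on expanding horocycles and simultaneous equidistribution of Hecke orbits}
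\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the Hecke orbits of degree $n$ attached to two non-isomorphic rational quaternion algebras, at least one of them definite, equidistribute jointly as $n\to\infty$, uniformly over all projective identifications of the two orbits. The result is unconditional and comes with a rate. It includes prime degrees, where in general no unipotent or diagonal action is available. In particular, the curves $n$-isogenous to an elliptic curve over $\overline{\Q}$, with or without complex multiplication, equidistribute simultaneously at two supersingular primes, and also at one supersingular prime and the complex place. For a single definite algebra and prime degree we prove the analogue of the mixing conjecture.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $q$ be an odd prime and $\Gamma=\SL_2(\Z)$. Up to left multiplication by $\Gamma$ there are $q+1$ integer matrices of determinant $q$, and they are told apart by their kernels modulo $q$. After scaling, all but two of them are the primitive rational points
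\[
\mathbf p_k=\Gamma\begin{pmatrix}1&k/q\\0&1\end{pmatrix}\begin{pmatrix}q^{-1/2}&0\\0&q^{1/2}\end{pmatrix}\qquad(k\in\F_q^\times)
\]
on the closed horocycle of length $q$. The ring $\mathcal H$ of Hurwitz quaternions behaves in the same way. Once an isomorphism $\iota:\mathcal H/q\mathcal H\to M_2(\F_q)$ is chosen, each line in $\F_q^2$ is the kernel of exactly $24$ quaternions of norm $q$. One may ask whether a matrix and a quaternion with the same kernel are statistically independent, that is, whether the sets
\[
\mathcal Q(q,\iota)=\Big\{\big(\mathbf p_k,\tfrac{\alpha}{\sqrt q}\big):k\in\F_q^\times,\ \alpha\in\mathcal H,\ \nr\alpha=q,\ \iota(\alpha)\tbinom{-k}{1}=0\Big\}
\]
equidistribute in $\Gamma\backslash\SL_2(\R)\times S^3$. Each of the two projections is essentially a Hecke orbit, and so it equidistributes \cite{COU}.

Joint distribution problems for the points $\mathbf p_k$ were studied by Einsiedler, Luethi and Shah \cite{ELS}, who paired them with $k/q$ and with its modular inverse. Blomer and Michel \cite{BM} paired $\mathbf p_k$ with $\mathbf p_{bk}$, in part under the Ramanujan conjecture; see also \cite{As}. These pairings respect multiplication of $k$ by small primes. The resulting measures are therefore invariant under a diagonal group, and the joinings theorem of \cite{EL} applies to their limits. In our problem the two copies of the projective line are matched by an arbitrary M\"obius transformation, and this invariance is lost.

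The question makes sense for any quaternion algebra $B$ over $\Q$. Let
\[
X_B=B^\times\backslash B_\A^\times/\R^\times\widehat\Ocal^\times,
\]
where $\Ocal$ is a maximal order, and equip $X_B$ with its Haar probability measure. For the matrix algebra this is $\Gamma\backslash\SL_2(\R)$. For definite $B$ it is a finite union of quotients of $\SO_3(\R)$. If $n$ is coprime to the discriminant of $B$, the Hecke orbit of degree $n$ of a point $[g]$ consists of points $[gh_x]$ indexed by $x\in\P_n=\P^1(\Z/n\Z)$, cf.\ Section~\ref{sec:setup}. We write $\E$ for the mean over a finite set, $n^*$ for the largest prime power dividing $n$, and $\Scal_8$ for an $L^2$-Sobolev norm of degree $8$. Our first main result is the following.

\begin{thm}\label{thm:main}
There is an absolute constant $\delta>0$ with the following property. Let $B_1,B_2$ be non-isomorphic quaternion algebras over $\Q$, with $B_2$ definite. Fix a compact set $\Omega\subseteq X_{B_1}$ and an $\SO_3(\R)$-finite function $f$ on $X_{B_2}$. Then
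\[
\Big|\E_{x\in\P_n}\varphi(g_1h_x)f(g_2h_{\gamma x})-\int\varphi\int f\Big|\ll_{B_1,B_2,\Omega,f}(\log n^*)^{-\delta}\Scal_8(\varphi)
\]
for all $n>1$ coprime to both discriminants, all $g_1,g_2$ with $[g_1]\in\Omega$, all $\gamma\in\GL_2(\Z/n\Z)$ and all $\varphi\in C_c^\infty(X_{B_1})$.
\end{thm}

As $n^*\to\infty$ with $n$, the pairs equidistribute in $X_{B_1}\times X_{B_2}$. This answers the question above.

\begin{cor}\label{cor:sphere}
The sets $\mathcal Q(q,\iota)$ equidistribute in $\Gamma\backslash\SL_2(\R)\times S^3$ as $q\to\infty$, uniformly in $\iota$.
\end{cor}

Arbitrary identifications $\gamma$ arise when one elliptic curve is viewed at two places. Let $v$ be a place of $\overline\Q$. If $v$ is given by an embedding in $\C$, let $Y_v$ be the modular surface with its hyperbolic probability measure and put $\mathrm{red}_vE=E(\C)$. If $v$ lies over a prime $p$, let $Y_v$ be the set of supersingular curves over $\overline\F_p$, with the probability measure proportional to $1/|\mathrm{Aut}|$, and let $\mathrm{red}_v$ denote reduction.

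\begin{cor}\label{cor:elliptic}
Let $v_1,v_2$ be places of $\overline\Q$ over distinct places of $\Q$, and let $E/\overline\Q$ be an elliptic curve with supersingular reduction at the finite ones among them. Then the pairs
\[
\big(\mathrm{red}_{v_1}(E/C),\mathrm{red}_{v_2}(E/C)\big)\qquad(C\subseteq E\text{ cyclic of order }n)
\]
equidistribute in $Y_{v_1}\times Y_{v_2}$ as $n\to\infty$ through all integers coprime to the residue characteristics.
\end{cor}

At one place this is known \cite{COU,Me}. For powers of a fixed prime, simultaneous results of this type follow from Ratner's theorems, as Vatsal \cite{Va} and Cornut \cite{Co} discovered; see also \cite{Sh,Zh}. For curves with complex multiplication the class group provides a torus action. Aka, Luethi, Michel and Wieser \cite{ALMW} used it, together with \cite{EL}, to treat varying conductors and any number of places, and an analytic approach for two factors is given in \cite{BBR}. Neither source of invariance is present for prime degree and a curve without complex multiplication, and to our knowledge this case was open.

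If the two algebras coincide, there is an obstruction. For supersingular curves $E,E'$ and an isomorphism $\gamma:E[q]\to E'[q]$, the curves $E/C$ and $E'/\gamma C$ are correlated when an isogeny of small degree restricts to a multiple of $\gamma$. Let $s_q$ be the square root of the least such degree; the general definition is \eqref{eq:lattice}. We show that this is the only obstruction.

\begin{thm}\label{thm:mixing}
Let $B$ be definite and fix an $\SO_3(\R)$-finite function $f$ on $X_B$. For all primes $q$ not dividing the discriminant, all $g_1,g_2$ and all $\varphi\in C^\infty(X_B)$ we have
\[
\Big|\E_{x\in\P_q}\varphi(g_1h_x)f(g_2h_x)-\int\varphi\int f\Big|\ll_{B,f}\big((\log q)^{-\delta}+s_q(g_1,g_2)^{-1/2}\big)\Scal_8(\varphi).
\]
Along any sequence with $q\to\infty$, the pairs equidistribute in $X_B\times X_B$ if and only if $s_q(g_1,g_2)\to\infty$.
\end{thm}

This is the analogue for Hecke orbits of the mixing conjecture of Michel and Venkatesh \cite{MV}, which concerns toral packets and was studied in \cite{Kh,BBK}. The shift by a torus element is here replaced by an arbitrary element of $\mathrm{PGL}_2(\F_q)$.

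Our method has limits. It treats two factors, the rate is logarithmic, and it needs Deligne's bound in one of the factors. In particular we do not treat two copies of the modular surface.

\subsection*{A sketch of the proof of Theorem \ref{thm:main}}
Suppose that $n=q$ is prime and that $f$ is a non-constant Hecke eigenfunction on supersingular curves, with normalized eigenvalues $\lambda(m)$. We first correlate $f$ with itself. Let $L$ be the lattice of homomorphisms $E\to E'$ that restrict to a multiple of $\gamma$. The trace of the theta series of $L$ to the level of $f$ turns out to be a multiple of the sum of the theta series of the lattices $\mathrm{Hom}(E/C,E'/\gamma C)$. Up to smoothing and a constant factor, unfolding then gives
\[
\E_C\,f(E/C)\overline{f(E'/\gamma C)}\approx\sum_{\alpha\in L,\ 0<\deg\alpha\le q^2}\frac{\lambda(\deg\alpha)}{\sqrt{\deg\alpha}}.
\]
The lattice $L$ has index $q^3$. For generic $\gamma$ the sum therefore has about $q$ terms of size about $1/q$. As $|\lambda(p)|$ is less than $1$ on average, a sieve saves a power of $\log q$.

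It follows that the translates of the function $C\mapsto f(E/C)$ under small elements of $B_1^\times$ are almost orthogonal, with few exceptions. Indeed, many exceptions would force $B_1\cong B_2$. The Hecke operators on $X_{B_1}$ are built from exactly these elements, and amplification gives the theorem.

Several of these ideas have precedents. Unfolding followed by a sieve is Holowinsky's approach to mass equidistribution \cite{Ho}. Sieves were applied to mixing problems in \cite{Kh,BM}. Our sieve lemma follows Erd\H os and Shiu \cite{Er,Shi}, and polynomial majorants for $|\lambda(p)|$ go back to \cite{EMS}. Theta kernels are used to isolate a single eigenform in \cite{KNS}. The reduction of twisted Hecke orbits to correlations under $\mathrm{PGL}_2(\F_q)$ is the strategy of Fouvry, Kowalski and Michel \cite{FKM} for trace functions, and the amplifier is of the type used in \cite{IS}.

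\subsection*{Structure of the article}
Section~\ref{sec:setup} introduces the adelic language and deduces the corollaries. Section~\ref{sec:sobolev} collects facts on Sobolev norms and Hecke operators. Section~\ref{sec:theta} bounds correlations by lattice sums, which are estimated in Section~\ref{sec:sieve}. Section~\ref{sec:product} contains the amplification and the proofs of both theorems.

\section{The adelic extension}\label{sec:setup}
\subsection{Quaternionic quotients and Hecke orbits}
Let $N$ be the product of the primes ramified in $B$, and put $K=\widehat\Ocal^\times$. For $p\nmid N$ we fix an identification $\Ocal_p=M_2(\Z_p)$. The centre $\A^\times$ acts trivially on $X_B$, and $G_\infty=B_\infty^\times/\R^\times$ acts on the right.

Let $(n,N)=1$. For a line $x\in\P_n$ choose $h_x\in B_\A^\times$ which is trivial at the places not dividing $n$ and maps $\prod_{p|n}\Z_p^2$ onto the preimage of $x$. Then
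\begin{equation}\label{eq:equivariance}
kh_xK=h_{kx}K\qquad(k\in K).
\end{equation}
Hence the element $\gamma$ in Theorem~\ref{thm:main} can be absorbed in $g_2$.

If $B=M_2(\Q)$, we attach to $[g]$ the lattice $g_\infty^{-1}(\Q^2\cap g_{\mathrm f}\widehat\Z^2)$, scaled to covolume one. The points $[gh_x]$ then correspond to its sublattices with quotient $\Z/n\Z$.

\begin{proof}[Proof of Corollaries \ref{cor:sphere} and \ref{cor:elliptic} assuming Theorem \ref{thm:main}]
Suppose that $\alpha\in\Ocal$ has norm $q$ and kernel $x$ modulo $q$. The finite part of $\alpha h_x$ lies in $qK$, so $[h_x]=[\alpha_\infty]$. We apply this to $M_2(\Z)$ and to $\mathcal H$, for which $X_B=\mathcal H^\times\backslash S^3$. Any $\iota$ differs from the fixed identification by an inner automorphism, which supplies $\gamma$. Since $\mathcal Q(q,\iota)$ is $\mathcal H^\times$-invariant, Corollary~\ref{cor:sphere} follows.

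If $v$ lies over $p$, let $B$ be ramified at $p$ and $\infty$. By Deuring's correspondence \cite[Chapter 42]{Vo} we have $Y_v=X_B/G_\infty$ as measure spaces. The quotients of a curve $[g]$ by its cyclic subgroups of order $n$ are the $[gh_x]$, where the labelling comes from a basis of the $n$-torsion. For archimedean $v$ the same holds with $B=M_2(\Q)$ and $Y_v=X_B/\SO_2(\R)$. In both cases the $n$-torsion of $\mathrm{red}_vE$ is identified with $E[n]$. The labellings at $v_1$ and $v_2$ thus differ by some $\gamma\in\GL_2(\Z/n\Z)$, and Corollary~\ref{cor:elliptic} follows.
\end{proof}

\subsection{The lattice attached to a pair of points}
Given $g,g'\in B_\A^\times$ and $\alpha\in B$, write $\tilde\alpha=g^{-1}\alpha g'$ and set
\[
R=R(g,g')=\{\alpha\in B:\tilde\alpha_{\mathrm f}\in\widehat\Ocal\}.
\]
Let $Q$ be the positive rational multiple of the reduced norm which, for every $p$, agrees with $\alpha\mapsto\nr\tilde\alpha_p$ up to a factor in $\Z_p^\times$. Then $Q$ is integral on $R$, and its bilinear form $\langle\cdot,\cdot\rangle$ has determinant $N^2$. If $g=g'$, then $R$ is a maximal order and $Q=\nr$.

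For definite $B$ we put $|\alpha|=Q(\alpha)^{1/2}$ and
\begin{equation}\label{eq:lattice}
L_n=L_n(g,g')=\{\alpha\in B:\tilde\alpha_{\mathrm f}\in\widehat\Z+n\widehat\Ocal\},\qquad s_n(g,g')=\min_{0\ne\alpha\in L_n}|\alpha|.
\end{equation}
The lattice $L_n$ has index $n^3$ in $R$, and $L_n/nR$ is cyclic. By Minkowski's second theorem all successive minima of $R$ are $\asymp1$. Hence the successive minima $s_n=\mu_1\le\dots\le\mu_4$ of $L_n$ satisfy $\mu_4\ll n$ and
\begin{equation}\label{eq:minima}
\mu_1\mu_2\mu_3\mu_4\asymp n^3,\qquad\mu_1\mu_2\mu_3\gg n^2,\qquad\mu_1\mu_2\gg n.
\end{equation}
In particular
\begin{equation}\label{eq:count}
\#\{\alpha\in L_n:0<|\alpha|\le Y\}\ll Y/s_n+Y^2/n+Y^4/n^3.
\end{equation}
From now on implied constants may depend on the algebras and on the fixed function $f$, but not on $n$ or on the base points. Statements for bounded $n$ are trivial, so we assume that $n$ is large whenever this is convenient.

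\section{Sobolev norms and Hecke operators}\label{sec:sobolev}
\subsection{The height function}
For $B=M_2(\Q)$ let $\height(g)=|v|^{-2}$, where $v$ is a shortest non-zero vector of the lattice attached to $[g]$. For other $B$ put $\height=1$. Let $\Scal_D(\psi)^2$ be the sum of $\|Y\psi\|_2^2$ over all monomials $Y$ of degree at most $D$ in a fixed basis of the Lie algebra of $G_\infty$.

A bounded subset of $G_\infty$ maps to its orbit through $[g]$ with multiplicity $O(\height(g))$. The Sobolev embedding theorem therefore gives
\begin{equation}\label{eq:sobolev}
|\psi(g)|\ll\height(g)^{1/2}\Scal_2(\psi).
\end{equation}
Fix a submultiplicative norm on $B_\infty$. We also have
\begin{equation}\label{eq:discrete}
\|\tilde\xi_\infty\|\gg\height(g)^{-1}\qquad(0\ne\xi\in R(g,g)).
\end{equation}
For a division algebra this follows from $|\nr\xi|\ge1$. For the matrix algebra, $\tilde\xi_\infty$ maps some vector of a reduced basis to a non-zero lattice vector.

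\begin{lem}\label{lem:height}
The proportion of $x\in\P_n$ with $\height(gh_x)\ge Y$ is $\ll\height(g)/Y$. If $n$ is a prime power, it is also $\ll Y^{-1}+(\height(g)/nY)^{1/2}$.
\end{lem}
\begin{proof}
We may assume $B=M_2(\Q)$. For such an $x$, the corresponding sublattice contains a vector $dv$ of length at most $(n/Y)^{1/2}$, where $d\mid n$ and $v$ is primitive in the lattice of $[g]$. Given $d$ and $v$, this determines $x$ modulo $n/d$. The number of primitive vectors of length at most $\rho$ is zero if $\rho<\height(g)^{-1/2}$, and is $O(\rho^2+1)$ otherwise. In particular it is $O(\height(g)\rho^2)$. A computation at each prime gives
\[
\sum_{d|n}\frac{n}{d^2|\P_{n/d}|}\le\zeta(2),
\]
and the first bound follows. For the second bound, the terms $O(\rho^2)$ contribute $O(1/Y)$. The terms $O(1)$ contribute $\ll\sum d/n$, summed over the divisors $d\le(n\,\height(g)/Y)^{1/2}$ of $n$, and this is a geometric sum.
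\end{proof}

\subsection{Hecke operators}
Let $H_m$ be a set of representatives for $\{h\in\widehat\Ocal:\nr h\in m\widehat\Z^\times\}/K$, trivial at the primes not dividing $m$, and put
\[
T_m\psi(g)=m^{-1/2}\sum_{h\in H_m}\psi(gh).
\]
These operators are self-adjoint and commute with each other and with $G_\infty$. For primes $\ell\nmid N$ we have $T_\ell^2-T_{\ell^2}=1$.

On functions of mean zero, the operator $\Av_n\psi(g)=\E_x\psi(gh_x)$ has $L^2$-norm
\begin{equation}\label{eq:gap}
\ll n^{-1/3}\ \text{ in general},\qquad\ll_\varepsilon n^{-1/2+\varepsilon}\ \text{ for definite }B,
\end{equation}
by \cite{JL} together with \cite{KS} and \cite{De} respectively. The second bound holds uniformly when $\Ocal$ is replaced by an Eichler order of level coprime to $n$.

\begin{lem}\label{lem:amplifier}
Let $q$ be a prime and let $P$ be large. Let $\Mcal$ consist of the numbers $\ell$ and $\ell^2$ for the primes $\ell\in[P,2P]$ with $\ell\nmid qN$. Every $\varphi\in C_c^\infty(X_B)$ can be written as
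\[
\varphi=\int\varphi+\psi_0+\sum_{i=1}^IA_i\psi_i,\qquad A_i=\sum_{m\in\Mcal}\pm T_m,
\]
with $I\ll P^{1/5}\log P$ and smooth functions $\psi_i$ satisfying
\[
\Scal_6(\psi_0)\ll P^{-1/5}\Scal_8(\varphi),\qquad\Scal_6(\psi_i)\ll\frac{\log P}{P}\Scal_6(\varphi)\quad(i\ge1).
\]
\end{lem}
\begin{proof}
Let $\psi_0$ be the spectral component of $\varphi$ on which the Casimir operator exceeds $P^{1/5}$ in absolute value. It satisfies the stated bound.

By Weyl's law and the dimension formula for holomorphic forms, the remaining spectrum contains $O(P^{1/5})$ cuspidal representations. For $B=M_2(\Q)$ it also contains Eisenstein series, with eigenvalues $\lambda_t(m)=\sum_{ab=m}(a/b)^{it}$ and $0\le t\ll P^{1/10}$. We cut this range into intervals of length $c/\log P$, with $c$ so small that each $\lambda_t(m)$, $m\in\Mcal$, varies by at most $1/8$ on each interval.

Every system of eigenvalues satisfies $|\lambda(\ell)|+|\lambda(\ell^2)|\ge1/2$. On each of the $I$ pieces we can thus choose the signs so that $A_i\gg P/\log P$. Let $\psi_i$ be $A_i^{-1}$ applied to the $i$-th component of $\varphi$. All these operators commute with $G_\infty$, which gives the Sobolev bounds.
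\end{proof}

\section{Theta series and correlations of Hecke orbits}\label{sec:theta}
In this section and the next, $B$ is definite, $n=q^e$ is a power of a prime $q\nmid N$, and $R,L_n$ belong to a fixed pair $(g,g')$.

Let $\chi_j$ be the character of the irreducible representation of $\SO_3(\R)$ of dimension $2j+1$. For a Schwartz function $\Phi$ on $B\otimes\A_{\mathrm f}$ put
\[
\Theta_\Phi(z)=\sum_{\alpha\in B}\Phi(\alpha)Q(\alpha)^j\chi_j(\tilde\alpha_\infty)e^{2\pi iQ(\alpha)z}.
\]
Here $Q^j\chi_j$ is a harmonic polynomial. We write $\Theta_L$ if $\Phi$ is the indicator function of $L\otimes\widehat\Z$. The transformation law of theta series states that, in weight $2j+2$,
\begin{equation}\label{eq:weil}
\Theta_\Phi|\sigma=\Theta_{\omega(\sigma^{-1})\Phi}\qquad(\sigma\in\Gamma),
\end{equation}
where $\omega=\bigotimes_p\omega_p$ is the Weil representation attached to $Q$ \cite{We}.

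We use the following standard properties. The representation $\omega_p$ is smooth and unitary. The element $u_b=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ acts by multiplication with $\mathbf e(bQ)$, where $\mathbf e$ is a character of conductor $\Z_p$. The element $\mathrm{diag}(a,a^{-1})$ sends $\Phi(\alpha)$ to $|a|_p^2\Phi(a\alpha)$. The Weyl element $w$ acts as the Fourier transform, up to a sign which is $+1$ for $p\nmid N$. Consequently, if $Q$ is integral on a lattice $L$ with dual $L^\#$, then $\SL_2(\Z_p)$ preserves the functions on $L_p^\#/L_p$, and it fixes $1_{L_p}$ if $L_p$ is self-dual. For $p\mid N$ the group $\Gamma_0(p)$ fixes $1_{R_p}$, and $R_p^\#\subseteq p^{-1}R_p$.

Choose an orthonormal Hecke eigenbasis of the $\chi_j$-isotypic part of $L^2(X_B)$, containing the constant function if $j=0$. By \cite{Ei,JL}, the eigenvalues of each non-constant member $f$ define a newform
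\[
\mathbf f(z)=\sum_{m\ge1}\lambda(m)m^{j+1/2}e^{2\pi imz}
\]
of weight $2j+2$ and level $N$. We fix $\mathbf f$ and put $\kappa(g,g')=\sum f(g)\overline{f(g')}$, summed over the members belonging to $\mathbf f$. Up to a constant, the $m$-th Fourier coefficient of $\Theta_{R(g,g')}$ is the kernel of $m^{j+1/2}T_m$ on the isotypic part. Therefore
\begin{equation}\label{eq:eichler}
\kappa(g,g')=c_{\mathbf f}\langle\Theta_{R(g,g')},\mathbf f\rangle,
\end{equation}
where the Petersson product is normalized to be independent of the level.

Finally, put $\Lambda(m)=|\lambda(m')|$, where $m'$ is the largest divisor of $m$ coprime to $N$. By \cite{De} we have $|\lambda|\le\Lambda\le\tau$, where $\tau$ is the divisor function.

\subsection{Two local computations}
Here we work at $q$. We identify $R_q$ with $M=M_2(\Z_q)$, so that $Q$ is a unit times the determinant, and we give $M$ volume one. Put $L=\Z_q+nM$ and $M_x=h_xMh_x^{-1}$. The lattices $M_x$ are self-dual and contain $L$.

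\begin{lem}\label{lem:average}
We have $\int_{\SL_2(\Z_q)}\omega_q(k)1_L\,dk=n^{-2}\,\E_{x\in\P_n}1_{M_x}$.
\end{lem}
\begin{proof}
Let $\Phi_0$ be the left-hand side, which is the orthogonal projection of $1_L$ to the invariant vectors. The function $\Psi=\E_x1_{M_x}$ is invariant, so
\[
\langle\Phi_0,\Psi\rangle=\langle1_L,\Psi\rangle=n^{-3}.
\]
The volume of $M_x\cap M_{x'}$ is $q^{-d}$, where $d$ is the distance of the corresponding vertices in the Bruhat--Tits tree. Hence
\[
\|\Psi\|^2=\frac1{|\P_n|}\Big(1+\sum_{i=1}^{e-1}(q^i-q^{i-1})q^{-2i}+q^{-e}\Big)=\frac1n.
\]

Next we claim that $\Phi_0(0)=n^{-2}$. For any $\Phi$, the function $k\mapsto\omega_q(k)\Phi(0)$ on $\SL_2(\Q_q)$ transforms on the left by the modular character of the Borel subgroup. So, for a constant $c$,
\[
\int_{\SL_2(\Z_q)}\omega_q(k)\Phi(0)\,dk=c\int_{\Q_q}\omega_q(wu_b)\Phi(0)\,db=c\lim_{i\to\infty}q^i\int_{Q(\alpha)\in q^i\Z_q}\Phi(\alpha)\,d\alpha.
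\]
If $\alpha\in t+nM$ with $t\in\Z_q\setminus n\Z_q$, then $Q(\alpha)$ has the same valuation as $t^2$, which is less than $2e$. The last expression is therefore the same for $1_L$ as for $1_{nM}$. By scaling it is $n^{-2}$ times its value for $1_M$, and that value is $1$. This proves the claim.

As $\Phi_0$ is constant on $L$, we get $\|\Phi_0\|^2=\langle\Phi_0,1_L\rangle=n^{-5}$. Thus $\|\Phi_0-n^{-2}\Psi\|^2=n^{-5}-2n^{-5}+n^{-5}=0$.
\end{proof}

For $k\in\SL_2(\Z_q)$ with lower left entry $c$, put $r(k)=n^2/\gcd(c,n^2)$. Note that $r(k^{-1})=r(k)$.

\begin{lem}\label{lem:gauss}
Let $r=r(k)$. The function $\omega_q(k)1_L$ is supported on $L+\frac nrM$ and is bounded by $\sqrt2\,r^{-3/2}$.
\end{lem}
\begin{proof}
Upper triangular elements of $\SL_2(\Z_q)$ fix $1_L$ and preserve both assertions. We may thus assume that $k$ is lower triangular and unipotent, with $c\in\frac{n^2}r\Z_q$. Then $\omega_q(k)1_L(\alpha)$ is the mean of $\mathbf e(\langle\beta,\alpha\rangle-cQ(\beta))$ over $\beta\in L^\#$.

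Since $L^\#\subseteq n^{-1}M$, the function $\mathbf e(-cQ)$ on $L^\#$ is periodic modulo $L^\#\cap\frac rnM$. The support therefore lies in the dual lattice $L+\frac nrM$.

By differencing, the squared modulus of the mean is at most the proportion of $\beta\in L^\#$ with $c\beta\in L$. This suffices if $r=1$. Otherwise $c$ is a unit times $n^2/r$. The lattice $L^\#$ contains $n^{-1}\beta_0$ for every $\beta_0\in M$ of trace zero. The condition $\frac nr\beta_0\in L$ forces $r$ to divide the off-diagonal entries of $\beta_0$ and twice its diagonal entries. So the proportion is at most $2r^{-3}$.
\end{proof}

\subsection{Unfolding}
For a divisor $m>1$ of $n$ define
\[
\Sigma(m)=\sum_{\alpha\in L_m,\ q\nmid Q(\alpha)}\frac{\Lambda(Q(\alpha))}{|\alpha|}\Big(1+\frac{|\alpha|}m\Big)^{-10}.
\]

\begin{prop}\label{prop:unfolding}
We have
\[
\E_{x\in\P_n}\kappa(gh_x,g'h_x)\ll n^{-1/2}+\sum_{r|n,\ r<n}r^{-1/2}\Sigma(n/r).
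\]
\end{prop}
\begin{proof}
The lattice $R(gh_x,g'h_x)$ equals $M_x$ at $q$ and agrees with $L_n$ at all other primes. The group $\Gamma_0(N)$ is dense in $\SL_2(\Z_q)$. By \eqref{eq:weil} and Lemma~\ref{lem:average}, the mean of $\Theta_{L_n}$ under $\Gamma_0(N)$ is $n^{-2}\E_x\Theta_{R(gh_x,g'h_x)}$. With \eqref{eq:eichler} we obtain
\begin{equation}\label{eq:identity}
\E_x\kappa(gh_x,g'h_x)=c_{\mathbf f}\,n^2\langle\Theta_{L_n},\mathbf f\rangle=c_{\mathbf f}\,n^2\int_{\Gamma\backslash\mathbb H}\E_\sigma\mathcal F(\sigma z)\,\frac{dt\,dy}{y^2}.
\end{equation}
Here $z=t+iy$, $\mathcal F=\Theta_{L_n}\overline{\mathbf f}\,y^{2j+2}$, and $\sigma$ runs over $\Gamma$ modulo a sufficiently small principal congruence subgroup.

We now construct a partition of unity. Let $\phi(t)=e^{-\pi t^2/2}-2e^{-2\pi t^2}$. By Poisson summation, the sum of $\phi(|v|)$ over the non-zero vectors of any planar lattice of covolume one equals $1$. Put $V(y)=\sum_{a\in\Z\setminus\{0\}}\phi(a/\sqrt y)$. Then $V$ decays rapidly as $y\to0$, and it is bounded because $\int_\R\phi=0$. Grouping vectors by direction gives
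\[
1=\sum_{\pm(c,d)\text{ primitive}}V\Big(\frac{n^2y}{|cn^2z+d|^2}\Big)=\sum_{\rho\in\Gamma_\infty\backslash\Gamma}V\Big(\frac{n^2\operatorname{Im}\rho z}{r(\rho)^2}\Big),
\]
where $\Gamma_\infty$ is the stabilizer of $\infty$. For the second equality, write $(cn^2,d)=r\cdot(c',d')$ with $(c',d')$ primitive. Then $r=\gcd(n^2,d)=n^2/\gcd(c',n^2)$.

Insert this identity in \eqref{eq:identity} at the point $\sigma z$, and substitute $\rho'=\rho\sigma$ and $\sigma'=\sigma\rho'^{-1}$. Since $r(\rho)=r(\sigma')$, unfolding the sum over $\rho'$ yields
\begin{equation}\label{eq:unfolded}
\E_x\kappa(gh_x,g'h_x)=c_{\mathbf f}\,n^2\int_0^\infty\!\!\int_0^1\E_\sigma V\Big(\frac{n^2y}{r(\sigma)^2}\Big)\mathcal F(\sigma z)\,\frac{dt\,dy}{y^2}.
\end{equation}
The integrand has period one in $t$. We may therefore replace each $\mathcal F(\sigma z)$ by its mean value in $t$.

As $N$ is squarefree, Atkin--Lehner theory shows that $\mathbf f|\sigma$ is a bounded multiple of $\mathbf f((z+a)/d)$ with $d\mid N$ and $a\in\Z$. Its Fourier coefficient at $\nu$ thus vanishes unless $N\nu\in\N$, and it is $\ll\Lambda(N\nu)\nu^{j+1/2}$. Moreover
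\[
\int_0^\infty\Big|V\Big(\frac{n^2y}{r^2}\Big)\Big|\,y^{2j}e^{-4\pi\nu y}\,dy\ll\nu^{-2j-1}\Big(1+\frac{r\sqrt\nu}{n}\Big)^{-10}.
\]
The proportion of $\sigma$ with $r(\sigma)=r$ is at most $r/n^2$. By \eqref{eq:weil} and Lemma~\ref{lem:gauss}, the right-hand side of \eqref{eq:unfolded} is
\[
\ll\sum_{r|n^2}r^{-1/2}\sum_{\substack{\alpha\in N^{-1}(L_n+\frac nrR)\\NQ(\alpha)\in\N}}\frac{\Lambda(NQ(\alpha))}{|\alpha|}\Big(1+\frac{r|\alpha|}n\Big)^{-10}.
\]

For $r\ge n$ the lattice is $\frac n{rN}R$ and the first factor of each term is bounded. These $r$ contribute $O(n^{-1/2})$. For $r<n$ put $m=n/r$, so that $L_n+mR=L_m$, and replace $\alpha$ by $N\alpha$. The elements of $mR$ contribute $O(\tau(m^2)/m)$ to the inner sum. Every other element of $L_m$ has the form $d\alpha'$ with $d\mid m$, $d<m$, $\alpha'\in L_{m/d}$ and $q\nmid Q(\alpha')$. For given $d$ these contribute $\ll\tau(d^2)d^{-1}\Sigma(m/d)$. Since $\sum_{d|n}\tau(d^2)d^{-1/2}\ll1$, the proposition follows.
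\end{proof}

\section{Effective decay of correlations}\label{sec:sieve}
We estimate $\Sigma(m)$ by cutting $L_m$ into parallel planes and sieving on each of them. In this section $C$ denotes an absolute constant which may change from line to line.

\subsection{A sieve in two variables}
\begin{lem}\label{lem:sieve}
Let $m$ be large. Let $U\in\Z[x_1,x_2]$ be a quadratic polynomial with coprime coefficients, whose quadratic part has discriminant $\Delta$ with $0<|\Delta|\le m^{10}$. Let $\varrho(d)$ be the density of the zeros of $U$ modulo $d$. Let $\mathcal B\subseteq\Z^2$ be a box with sides at least $m^{1/1000}$ on which $|U|\le m^{10}$. Then every multiplicative function $0\le\vartheta\le\tau$ satisfies
\[
\sum_{x\in\mathcal B,\ U(x)\ne0}\vartheta(|U(x)|)\ll|\mathcal B|(\log\log m)^C\exp\Big(\sum_{p\le m}\varrho(p)(\vartheta(p)-1)\Big).
\]
\end{lem}
\begin{proof}
We first show that
\begin{equation}\label{eq:density}
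\varrho(p^i)\le2p^{-\lceil i/2\rceil},\qquad\text{and}\qquad\varrho(p^2)\ll p^{-2}\ \text{ if }p\nmid2\Delta.
\end{equation}
If $U$ is constant modulo $p$, it has no zeros. Otherwise, after a linear change of variables, it is non-constant modulo $p$ on every line $x_2=\text{const}$. On such a line it is a product of two primitive factors of degree at most one over $\overline\Z_p$. At a zero modulo $p^i$ one factor has absolute value at most $p^{-i/2}$, and this determines $x_1$ modulo $p^{\lceil i/2\rceil}$. The second bound follows from Hensel's lemma, as $U$ has at most one singular zero modulo $p$.

Put $\theta=10^{-5}$, $u=(\log\log m)^2$ and $z=m^{1/u}$. A union of residue classes to a modulus at most $m^{3\theta}$ has the expected density in $\mathcal B$, up to an error $O(m^{-1/2000})$. The exponential in the lemma is $\gg(\log m)^{-2}$, so these errors will be negligible.

An integer $1\le b\le m^{10}$ is a product of $O(1)$ factors, each of which is prime or at most $m^\theta$. Hence $b$ has a divisor $d\le m^\theta$ with
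\begin{equation}\label{eq:divisor}
\tau(b)\le(2\tau(d))^C.
\end{equation}
Together with \eqref{eq:density}, this shows that the sum of $\tau(|U(x)|)^2$ over our range is $\ll|\mathcal B|(\log m)^C$.

Write $|U(x)|=ab$, where $a$ collects the prime factors $p\le z$. If $a>m^\theta$, then $U(x)$ has a $z$-smooth divisor in $(m^\theta,m^{2\theta}]$. By Rankin's trick the proportion of such $x$ is
\[
\ll m^{-\theta/\log z}\prod_{p\le z}\sum_{i\ge0}\varrho(p^i)p^{i/\log z}\ll e^{-\theta u}(\log m)^C.
\]
By the Cauchy--Schwarz inequality they are negligible.

For the other $x$ we apply \eqref{eq:divisor} to $b$. Fix $a,d\le m^\theta$, where $d$ has no prime factor up to $z$. We have to count those $x$ for which $U(x)$ is divisible by $ad$ but by no odd prime $p\le z$ with $p\nmid a$. By an upper bound sieve of dimension two and level $m^\theta$ \cite[Chapter 6]{IK}, their proportion is
\[
\ll\varrho(a)\varrho(d)\prod_{2<p\le z,\ p\nmid a}(1-\varrho(p))+m^{\theta-1/2000}.
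\]
We multiply by $\vartheta(a)(2\tau(d))^C$ and sum over $a$ and $d$. The result is
\[
\ll\prod_{2<p\le z}\Big(1-\varrho(p)+\sum_{i\ge1}\vartheta(p^i)\varrho(p^i)\Big)\prod_{z<p\le m}\Big(1+\frac Cp\Big).
\]
By \eqref{eq:density}, the terms with $i\ge2$ add up to $O(p^{-2})$ if $p\nmid\Delta$ and to $O(p^{-1})$ otherwise. The primes dividing $\Delta$ and the primes in $(z,m]$ affect the bound only by a factor $(\log\log m)^C$.
\end{proof}

\subsection{Hecke eigenvalues at primes}
\begin{lem}\label{lem:primes}
There is an absolute constant $\delta_0>0$ such that, for $m\ge3$,
\[
\sum_{p\le m}\frac{|\lambda(p)|-1}p\le-2\delta_0\log\log m+O(1).
\]
If $D\in\N$ and $\chi$ is the primitive character attached to $\Q(\sqrt{-D})$, then also
\[
\sum_{p\le m}\frac{(1+\chi(p))(|\lambda(p)|-1)}p\le-2\delta_0\log\log m+\tfrac14\log D+O(1).
\]
\end{lem}
\begin{proof}
For $p\nmid N$ we have $\frac12\lambda(p^2)-(|\lambda(p)|-1)=\frac12(|\lambda(p)|-1)^2$. Moreover $\lambda(p^6)$ is a fixed polynomial in $\lambda(p)\in[-2,2]$, and it takes the value $1$ at $\pm1$. So there is an absolute constant $0<\epsilon\le1/10$ with
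\begin{equation}\label{eq:majorant}
|\lambda(p)|-1\le\tfrac12\lambda(p^2)+\epsilon\lambda(p^6)-\tfrac\epsilon2.
\end{equation}

The form $\mathbf f$ has squarefree level $N>1$ and trivial character, so it has no complex multiplication. By Newton and Thorne \cite{NT} all its symmetric powers are cuspidal automorphic representations. Let $\sigma=1+1/\log m$. For $k\in\{2,6\}$ the convexity bound gives
\[
\sum_{p\le m}\frac{\chi(p)\lambda(p^k)}p=\log|L(\sigma,\mathrm{Sym}^k\mathbf f\otimes\chi)|+O(1)\le\tfrac1{10}\log D+O(1).
\]
Without $\chi$ the sum is bounded above by a constant. Finally,
\[
\zeta(\sigma)L(\sigma,\chi)\ge\frac16\sum_{(a,b)\ne0}(a^2+Db^2)^{-\sigma}\gg D^{-2}\log m,
\]
so that $\sum_{p\le m}(1+\chi(p))/p\ge\log\log m-2\log D-O(1)$. We now sum \eqref{eq:majorant} against $1/p$ and against $(1+\chi(p))/p$, and take $\delta_0=\epsilon/4$.
\end{proof}

\subsection{Summation over the lattice}
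From now on $\eta=1/50$.

\begin{prop}\label{prop:decay}
If $s_n(g,g')\ge n^\eta$, then $\E_{x\in\P_n}\kappa(gh_x,g'h_x)\ll(\log n)^{-\delta_0}$.
\end{prop}
\begin{proof}
By \eqref{eq:count} we always have $\Sigma(m)\ll_\varepsilon m^\varepsilon$. This disposes of the terms $r>n^{\eta/2}$ in Proposition~\ref{prop:unfolding}. Since $rL_{n/r}\subseteq L_n$, we have $s_{n/r}\ge s_n/r$. It thus suffices to show that $\Sigma(m)\ll(\log m)^{-\delta_0}$ whenever $s_m\ge m^{1/100}$.

By \eqref{eq:count} again, the ranges $|\alpha|\le m^{1-1/600}$ and $|\alpha|>m^2$ contribute a negative power of $m$. After a dyadic decomposition it remains to prove
\begin{equation}\label{eq:dyadic}
\sum_{\substack{\alpha\in L_m,\ |\alpha|\le Y\\q\nmid Q(\alpha)}}\Lambda(Q(\alpha))\ll\Big(\frac{Y^2}m+\frac{Y^4}{m^3}\Big)(\log m)^{-\delta_0}
\end{equation}
for $m^{1-1/600}\le Y\le m^2$.

Let $\alpha_1,\dots,\alpha_4$ be a reduced basis of $L_m$. The vectors in \eqref{eq:dyadic} have coordinates $|x_i|\le X_i$, where $X_i\asymp Y/\mu_i$. By \eqref{eq:minima} we have $\mu_2^3\ll m^3/s_m$, and so $X_1,X_2\gg m^{1/600}$.

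Fix $\beta=x_3\alpha_3+x_4\alpha_4$ and write
\[
Q(x_1\alpha_1+x_2\alpha_2+\beta)=c_\beta\,U(x_1,x_2),
\]
where $U$ has coprime integer coefficients. We may assume that $q\nmid c_\beta$, since otherwise the plane does not contribute. Let $c_\beta'$ be the part of $c_\beta$ coprime to $N$. Call a prime \emph{bad} if it divides $2qN$, or the Gram determinant of $(\alpha_1,\alpha_2)$, or, when $\beta\ne0$, the Gram determinant of $(\alpha_1,\alpha_2,\beta)$. These integers are non-zero and of size $m^{O(1)}$, so the sum of $1/p$ over bad primes is $O(\log\log\log m)$. All prime factors of $c_\beta$ are bad.

Put $\vartheta(p^i)=i+1$ for bad $p$ and $\vartheta(p^i)=|\lambda(p^i)|$ otherwise. Then $\Lambda(c_\beta U)\le\tau(c_\beta')\vartheta(U)$, and we apply Lemma~\ref{lem:sieve}.

\emph{The planes with $\beta\ne0$.} At good primes the conic $U=0$ is smooth, so $\varrho(p)=1/p+O(p^{-2})$. By Lemma~\ref{lem:primes} the plane contributes $\ll\tau(c_\beta')X_1X_2(\log m)^{-\delta_0}$.

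We claim that $c_\beta'$ divides $x_3$ and $x_4$. The Gram matrix of the basis has determinant $N^2m^6$, so it is invertible modulo $c_\beta'$. Its upper left $2\times2$ block vanishes modulo $c_\beta'$, so the off-diagonal block is invertible. The claim now follows from $\langle\beta,\alpha_1\rangle\equiv\langle\beta,\alpha_2\rangle\equiv0$. As $c_\beta'$ also divides $Q(\alpha_1)$, we get
\[
\sum_{\beta\ne0}\tau(c_\beta')\ll\sum_{d|Q(\alpha_1)}\Big(\frac{X_3}d+\frac{X_3X_4}{d^2}\Big)\ll(X_3+X_3X_4)\log\log m.
\]
Lemma~\ref{lem:primes} saves $(\log m)^{-2\delta_0}$, so the factor $\log\log m$ can be absorbed. By \eqref{eq:minima} we have $X_1X_2(X_3+X_3X_4)\ll Y^3/m^2+Y^4/m^3$. These planes therefore satisfy \eqref{eq:dyadic}.

\emph{The plane $\beta=0$.} Since $L_m/mR$ is cyclic, some primitive vector of $\Z\alpha_1+\Z\alpha_2$ lies in $mR$. Hence $Q$ has discriminant $-m^2D$ on this lattice, with $D\in\N$, and $X_1X_2\asymp Y^2/(m\sqrt D)$. From $c_0^2\mid m^2D$ and $q\nmid c_0$ we get $c_0\mid D$. At good primes $\varrho(p)=(1+\chi(p))/p+O(p^{-2})$. By Lemmas~\ref{lem:sieve} and~\ref{lem:primes} the plane contributes
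\[
\ll\frac{Y^2}{m\sqrt D}\,\tau(D)D^{1/4}(\log m)^{-\delta_0}\ll\frac{Y^2}m(\log m)^{-\delta_0}.
\]
This proves \eqref{eq:dyadic}.
\end{proof}

\section{Equidistribution in the product of two quaternionic quotients}\label{sec:product}
Let $B_2$ be definite, let $n=q^e$ be large and coprime to both discriminants, and let $\height(g_1)\le n^{1/10}$. In the next two subsections we assume one of the following:
\begin{enumerate}
\item[(A)] $B_1\not\cong B_2$;
\item[(B)] $B_1=B_2$, $n=q$ is prime, and $s_q(g_1,g_2)>q^{1/4}$.
\end{enumerate}
Let $R_i=R(g_i,g_i)$. The maps $\xi\mapsto\tilde\xi_q$ identify both $R_1/nR_1$ and $R_2/nR_2$ with $M_2(\Z/n\Z)$. Congruences between elements of $R_1$ and $R_2$ refer to this identification, which respects traces and conjugation.

\subsection{Exceptional elements}
Call $\xi\in R_1$ \emph{exceptional} if $\|\tilde\xi_\infty\|\le n^\eta$ and $\alpha\equiv t\xi$ for some $t\in\Z$ and some $\alpha\in R_2$ with $0<|\alpha|\le n^\eta$.

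\begin{lem}\label{lem:exceptional}
For every $M\in\N$ there are $O(\tau(M^2))$ exceptional elements with $|\nr\xi|=M$.
\end{lem}
\begin{proof}
A maximal family of pairwise orthogonal such elements has at most four members. It therefore suffices to fix one such element $\xi_0$, with partner $\alpha_0$, and to count those $\xi$ for which $\zeta=\xi\bar\xi_0$ has non-zero trace.

Put $\beta=\alpha\bar\alpha_0\ne0$. Then $\beta$ is congruent to a multiple of $\zeta$. Taking traces, we find that
\[
\beta'=(\tr\zeta)\beta\quad\text{and}\quad\zeta'=(\tr\beta)\zeta\quad\text{satisfy}\quad\beta'\equiv\zeta'.
\]
Both $|\beta'|$ and $\|\tilde\zeta'_\infty\|$ are $O(n^{4\eta})$. In particular $\beta'\notin nR_2$, so $\tr\beta\ne0$. Consider a word of length at most four in elements $\beta'$ and their conjugates, and the same word in the corresponding $\zeta'$. Their traces are congruent integers of size $O(n^{16\eta})$, so they are equal.

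Suppose first that all the $\beta'$ commute. Then they lie in one imaginary quadratic field. The element $\beta'/\tr\beta$ has the same trace and norm as $\zeta$. It is thus an algebraic integer of norm $M^2$, which leaves at most $6\tau(M^2)$ possibilities. If $\zeta_1$ and $\zeta_2$ give the same value, then $(\tr\beta_1)(\tr\beta_2)(\zeta_1-\zeta_2)$ lies in $nR_1$ and has size $O(n^{6\eta})$. By \eqref{eq:discrete} it vanishes. This gives the bound.

Suppose now that $\beta_1'$ and $\beta_2'$ do not commute. Then $1,\beta_1',\beta_2',\beta_1'\beta_2'$ is a basis of the division algebra $B_2$. The family $1,\zeta_1',\zeta_2',\zeta_1'\zeta_2'$ has the same Gram matrix, so it is a basis of $B_1$. The multiplication table of such a basis is determined by the traces and norms of the two generators and the trace of their product. Hence $\beta_i'\mapsto\zeta_i'$ extends to an isomorphism of algebras. This contradicts (A).

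In case (B), the Skolem--Noether theorem shows that the equations $\zeta_i'\rho=\rho\beta_i'$, $i=1,2$, have a non-zero solution $\rho\in R(g_1,g_2)$. In a reduced basis of this lattice they form an integral linear system of rank at most three, with coefficients $O(n^{4\eta})$. By Cramer's rule we may take $|\rho|\ll n^{12\eta}$. Modulo $q$, the matrix $\tilde\rho_q$ commutes with the common images of $\beta_i'$ and $\zeta_i'$. These generate $M_2(\F_q)$, because the Gram determinant above is a non-zero integer of size $O(n^{32\eta})$ and hence coprime to $q$. So $\tilde\rho_q$ is scalar modulo $q$, that is, $\rho\in L_q(g_1,g_2)$. As $12\eta<1/4$, this contradicts (B).
\end{proof}

\subsection{Amplification}
Fix a newform $\mathbf f$ for $B_2$ as in Section~\ref{sec:theta}. Let $W(x)$ be the vector of the values $f(g_2h_x)$, where $f$ runs over the basis elements belonging to $\mathbf f$. Thus $\langle W(x),W(x')\rangle=\kappa(g_2h_x,g_2h_{x'})$.

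\begin{prop}\label{prop:amplification}
For all $\varphi\in C_c^\infty(X_{B_1})$ we have
\[
\E_{x\in\P_n}\varphi(g_1h_x)W(x)\ll(\log n)^{-\delta_0/15}\Scal_8(\varphi).
\]
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:amplifier} with $P=(\log n)^{\delta_0/3}$. The constant term is negligible by \eqref{eq:gap}. The term $\psi_0$ contributes $O(P^{-1/5}\Scal_8(\varphi))$ by \eqref{eq:sobolev} and Lemma~\ref{lem:height}. It thus suffices to prove that, for $A=\sum_{m\in\Mcal}\pm T_m$,
\begin{equation}\label{eq:goal}
\E_x(A\psi)(g_1h_x)W(x)\ll P^{1/2}(\log P)^{3/2}\Scal_6(\psi).
\end{equation}

\emph{Step 1: division into cells.} Let $H$ be the union of the sets $H_m$ for $m\in\Mcal$. We have $A\psi(g)=\sum_{h\in H}c_h\psi(gh)$, where $|c_h|=m^{-1/2}$ on $H_m$, so that $\sum|c_h|\ll P^2$. The heights of the points $[g_1h]$ are within a factor $4P^2$ of $\height(g_1)$. By reduction theory, $H$ splits into $O(\log P)$ cells with the following property. For each cell there are a point $b$ with $\height(b)\le n^{1/5}$ and a decomposition
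\[
g_1h\in\beta_h\,b\,w_hk_h\,\R^\times\qquad(\beta_h\in B_1^\times,\ k_h\in K)
\]
for all $h$ in the cell, where $w_h$ lies in a fixed small coordinate cube in $G_\infty$. Since $h$ commutes with $h_x$, we see from \eqref{eq:equivariance} that the cell contributes
\begin{equation}\label{eq:cell}
\E_{x\in\P_n}\sum_hc_h\,\psi(bh_xw_h)\,W(k_h^{-1}x)
\end{equation}
to \eqref{eq:goal}.

\emph{Step 2: almost orthogonality.} We claim that, for any coefficients $|c_h'|\le|c_h|$ supported on one cell,
\begin{equation}\label{eq:bessel}
\E_x\Big\|\sum_hc_h'W(k_h^{-1}x)\Big\|^2\ll P.
\end{equation}
Let $h\in H_m$ and $h'\in H_{m'}$ lie in the cell, and put $\xi=m'\beta_h\beta_{h'}^{-1}$. Then
\begin{equation}\label{eq:xi}
\tilde\xi_{\mathrm f}=h\,k_h^{-1}k_{h'}\,m'h'^{-1},\qquad\tilde\xi_\infty\in\R^\times w_h^{-1}w_{h'}.
\end{equation}
So $\xi\in R_1$, $|\nr\xi|=mm'$ and $\|\tilde\xi_\infty\|\ll P^2$. Regard $k=\tilde\xi_q\in\GL_2(\Z_q)$ as an adelic element of $B_2$. The pair $(h,h')$ enters \eqref{eq:bessel} through the correlation
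\[
\E_x\langle W(k_h^{-1}x),W(k_{h'}^{-1}x)\rangle=\E_x\kappa(g_2kh_x,g_2h_x).
\]
The lattice $L_n(g_2k,g_2)$ consists of the elements of $R_2$ congruent to a multiple of $\xi$. If $\xi$ is not exceptional, Proposition~\ref{prop:decay} bounds the correlation by $O(P^{-3})$. These pairs contribute $O(P^4\cdot P^{-3})$.

For given $m$ and $m'$ there are $O(1)$ exceptional $\xi$, by Lemma~\ref{lem:exceptional}. If $(m,m')=1$, then \eqref{eq:xi} shows that $\xi$ determines both $h$ and $h'$. These pairs contribute $\ll(\sum_{m\in\Mcal}m^{-1/2})^2\ll P$. If $m$ and $m'$ are powers of one prime, then for given $\xi$ each of $h,h'$ determines the other. There are then $O(\min(m,m'))$ pairs, and they contribute $O(1)$ for each prime. This proves \eqref{eq:bessel}.

\emph{Step 3: separation of variables.} Put $Z(x)=\height(bh_x)$. We multiply $w\mapsto\psi(bh_xw)$ by a fixed cutoff and expand it in a Fourier series on a larger cube. On the small cube this gives
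\[
\psi(bh_xw)=\sum_{\nu\in\Z^3}a_\nu(x)e_\nu(w),\qquad a_\nu(x)\ll(1+|\nu|)^{-4}Z(x)^{1/2}\Scal_6(\psi),
\]
by \eqref{eq:sobolev}, where $|e_\nu|=1$. We have $Z\le n\,\height(b)$, and so Lemma~\ref{lem:height} gives
\[
\E_xZ\,1_{Z\le P^4}\ll\log P,\qquad\E_xZ^{1/2}1_{Z>P^4}\ll P^{-2}.
\]
For each $\nu$ we estimate the terms of \eqref{eq:cell} with $Z>P^4$ trivially. To the other terms we apply the Cauchy--Schwarz inequality and \eqref{eq:bessel}, with $c_h'=c_he_\nu(w_h)$. It follows that \eqref{eq:cell} is $\ll(P\log P)^{1/2}\Scal_6(\psi)$. Summing over the cells gives \eqref{eq:goal}.
\end{proof}

\subsection{Completion of the proofs of Theorems \ref{thm:main} and \ref{thm:mixing}}
We take $\delta=\delta_0/15$. By linearity we may assume that $f$ is constant or one of the non-constant basis elements of Section~\ref{sec:theta}. For constant $f$ both estimates follow from \eqref{eq:sobolev} and \eqref{eq:gap}. So we assume that $f$ is a coordinate of $W$.

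\begin{proof}[Proof of Theorem \ref{thm:main}]
We absorb $\gamma$ in $g_2$ and write $n=n^*n'$, so that $\P_n=\P_{n^*}\times\P_{n'}$. For each $x'\in\P_{n'}$ with $\height(g_1h_{x'})\le(n^*)^{1/10}$, we apply Proposition~\ref{prop:amplification} to the modulus $n^*$ and the base points $g_1h_{x'}$ and $g_2h_{x'}$.

For the other $x'$, the mean over $\P_{n^*}$ is $\ll\height(g_1h_{x'})^{1/2}\Scal_2(\varphi)$, by \eqref{eq:sobolev} and Lemma~\ref{lem:height}. A second application of that lemma shows that these $x'$ contribute $\ll_\Omega(n^*)^{-1/20}\Scal_2(\varphi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mixing}]
Let $s=s_q(g_1,g_2)$. If $s>q^{1/4}$, Proposition~\ref{prop:amplification} applies. Otherwise the pairs lie on a Hecke correspondence of small degree, and we use the standard argument for small shifts, cf.\ \cite{BM,BBK}.

Let $\alpha\in L_q$ satisfy $|\alpha|=s$. Then $\tilde\alpha_q$ is a non-zero scalar modulo $q$, and by minimality $\alpha$ is primitive in $R(g_1,g_2)$. Let $\beta$ be obtained from $\tilde\alpha$ by replacing its component at $q$ with $1$. By \eqref{eq:equivariance},
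\begin{equation}\label{eq:graph}
[g_2h_x]=[g_1\tilde\alpha h_x]=[g_1h_x\beta].
\end{equation}
The mean in the theorem is therefore $\Av_q\Psi(g_1)$, where $\Psi(g)=\varphi(g)f(g\beta)$.

The function $\Psi$ is invariant under $K'=K\cap\beta K\beta^{-1}$. This is the unit group of an Eichler order, whose level $m$ is the part of $s^2$ coprime to $N$. By primitivity $m\asymp s^2$. On the cover defined by $K'$, the Sobolev embedding loses a factor $[K:K']^{1/2}\ll s^{1+\varepsilon}$. Hence \eqref{eq:gap} gives
\[
\Av_q\Psi(g_1)-\int\Psi\ll s^{1+\varepsilon}q^{-1/2+\varepsilon}\Scal_2(\varphi)\ll q^{-1/5}\Scal_2(\varphi).
\]
The mean of $f(gk\beta)$ over $k\in K$ is $\Av_m$ applied to a translate of $f$ by an element normalizing $K$. So $\int\Psi\ll m^{-1/3}\|\varphi\|_2\ll s^{-1/2}\|\varphi\|_2$, and the estimate follows.

Thus the pairs equidistribute if $s\to\infty$. If $s$ is bounded along a subsequence, then by \eqref{eq:graph} the pairs lie on the graph of a Hecke correspondence of bounded degree, composed with a rotation. Every limit measure along this subsequence is then supported on a three-dimensional subset of $X_B\times X_B$.
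\end{proof}

\end{document}
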